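\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\lra}{\leftrightarrow}
\newcommand{\eps}{\varepsilon}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\diam}{diam}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title[Percolation loops and the Brownian loop-soup]{The large loops of high-dimensional percolation form a critical Brownian loop-soup}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the macroscopic open loops of critical Bernoulli percolation in a high-dimensional box converge to the Brownian loop-soup of intensity $1/2$. This identifies the subsequential limits constructed by Carpenter and Werner, under their only assumption: $d\ge7$ and up-to-constants bounds on the two-point function, which are known for $d\ge11$. We also treat the near-critical window. There the limit is a massive loop-soup up to a sharp threshold, given by the first Dirichlet eigenvalue of the cube. From that threshold on, a single loop-cluster is dense in the box.
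\end{abstract}

\maketitle

\section{Introduction}

\subsection{General introduction}

Consider critical bond percolation in the box $\Lambda_N=[-N,N]^d\cap\Z^d$. When $d$ is large, the box contains about $N^{d-6}$ clusters of diameter comparable to $N$ \cite{Ai}, and a typical one looks like a tree from far away. These trees are now well understood. Blanc-Renaudie and Hutchcroft \cite{BH} proved that they converge to super-Brownian motion, and closely related results were obtained in \cite{CCHS2,CCHS3,CCFK}.

Carpenter and Werner \cite{CW} discovered that a few of the large clusters are not tree-like: a tight number of them contain a loop of macroscopic size. They showed that these loops have subsequential scaling limits, made of disjoint simple curves. They predicted that the limit is a Brownian loop-soup in the sense of \cite{LW}, and asked whether its intensity is the critical one, that is, the one related to the Gaussian free field \cite{LJ}. The limit theorems for typical clusters do not decide this, since the question concerns a vanishing fraction of the large clusters. The closest known result is that of Lupu and Werner \cite{LuW}, who obtained such a limit for loop-soup percolation on cable-graphs by means of exact identities specific to that model.

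In this paper we prove the prediction for Bernoulli percolation and show that the intensity is critical. We also determine exactly how far the picture extends into the near-critical window.

\subsection{Precise setup and main statements}

We consider nearest-neighbour bond percolation on $\Z^d$ and write $\tau_q(x,y)=P_q[x\lra y]$. Distances and diameters refer to the supremum norm $|\cdot|$, and $\|\cdot\|$ is the Euclidean norm. Put $\br x=\max(|x|,1)$ and $g(x,y)=\br{x-y}^{2-d}$. {\bf As in \cite{CW}, our standing assumption is that $d\ge7$ and}
\begin{equation}\label{tpe}
\tau_{p_c}(x,y)\asymp g(x,y).
\end{equation}
This is a theorem for $d\ge11$ \cite{H,FH} and a conjecture for $7\le d\le10$.

A \emph{trail} is a path that repeats no edge. A \emph{loop} is a closed trail, and it is \emph{simple} if it repeats no vertex. Being joined by two edge-disjoint open paths is an equivalence relation, whose classes are the \emph{loop-clusters} of \cite{CW}. Let $L_1(N),L_2(N),\dots$ be the loop-clusters of the percolation in $\Lambda_N$, divided by $N$ and ranked by decreasing diameter.

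The Brownian loop measure is
$$\mu=\int_{\R^d}dx\int_0^\infty\frac{dT}{T}\,(2\pi T)^{-d/2}\,P^T_{x,x},$$
where $P^T_{x,x}$ is the law of the standard Brownian bridge of duration $T$ from $x$ to $x$. We forget the root and the orientation of the loops. Let $D=(-1,1)^d$, and let
$$m_*=d\pi^2/8$$
be the first Dirichlet eigenvalue of $-\Delta/2$ in $D$. For $m<m_*$, let $\mathcal L_m$ be a Poisson process with intensity
$$\mu_m=\tfrac12\,e^{mT}\,1_{\{\gamma\subset D\}}\,\mu,$$
and let $\gamma_1,\gamma_2,\dots$ be its loops, ranked by decreasing diameter. The process $\mathcal L_0$ is the critical Brownian loop-soup in $D$.

\begin{theorem}[Convergence to the critical loop-soup]\label{T1}
At $p=p_c$, the sequence $(L_j(N))_{j\ge1}$ converges in law to the sequence of the ranges of the loops of $\mathcal L_0$, in the sense of finite-dimensional marginals for the Hausdorff distance.
\end{theorem}

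The time-parametrization of the Brownian loops can be recovered too. Call an edge of a loop-cluster $L$ \emph{pivotal} if it lies on every loop in $L$ of diameter at least $\diam(L)/2$. Pick a simple loop of this kind, by some fixed rule, and list the pivotal edges in their order along it. Let $X_L$ be the piecewise linear loop that visits their midpoints, divided by $N$, at time intervals
$$\zeta_N=\sigma_N/(p_cN^2),$$
where $\sigma_N$ is given by the next theorem. (If there is no such loop or no pivotal edge, $X_L$ is arbitrary.) Let $X_j(N)$ be the loop that corresponds to $L_j(N)$. The distance between two loops $\gamma,\gamma'$ of durations $T,T'$ is the infimum, over roots and orientations, of $|T-T'|+\sup_{0\le t\le1}|\gamma(tT)-\gamma'(tT')|$.

\begin{theorem}[The near-critical window]\label{T2}
There is a sequence $\sigma_N\asymp1$ such that the following holds for percolation in $\Lambda_N$ with parameter $p=p_c+m_N\sigma_N/N^2$.
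\begin{enumerate}
\item[(i)] If $m_N\to m\in(-\infty,m_*)$, then $(L_j(N),X_j(N))_{j\ge1}$ converges in law to $(\operatorname{range}(\gamma_j),\gamma_j)_{j\ge1}$, where the $\gamma_j$ are the loops of $\mathcal L_m$.
\item[(ii)] If $\liminf m_N\ge m_*$, then for each $\eta>0$, with probability tending to $1$, some $L_j(N)$ is within Hausdorff distance $\eta$ of the whole cube $[-1,1]^d$.
\end{enumerate}
If $\tau_{p_c}(0,x)\sim A\|x\|^{2-d}$ for some $A>0$, as is the case for $d\ge11$ \cite{H,FH}, then $\sigma_N$ can be taken to be constant.
\end{theorem}

Theorem \ref{T1} is contained in the case $m_N=0$. Part (i) confirms the massive limit suggested at the end of \cite{CW}. It is also remarked in \cite{CW} that the results of that paper persist for $|p-p_c|\le\kappa/N^2$. Part (ii) shows that, on the supercritical side, $\kappa$ cannot be arbitrarily large.

Here is why the intensity is $1/2$. We obtain the percolation from a slightly subcritical one, whose edges we call black, by sprinkling a density of order $\beta/N^2$ of further edges. If $\beta$ is large, a macroscopic loop becomes a \emph{necklace}: a cycle of $k$ distinct black clusters joined by $k$ sprinkled edges. The requirement that the clusters be distinct costs a constant factor $\theta$ per sprinkled edge. The same $\theta$ appears in Russo's formula for the two-point function, and the resulting differential equation forces the weight of one link of the necklace to be a Brownian resolvent. All lattice constants cancel. What remains is the factor $1/(2k)$ for the choices of a first edge and a direction, exactly as for cycles in the Erd\H os--R\'enyi graph. Necklaces are therefore distributed like the loops of $\frac12\mu$ observed at Poisson times.

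Several of these ideas have been used before. Sprinkling between subcritical clusters is central to the work of Blanc-Renaudie and Nachmias on the torus \cite{BN}. Factorizations in the spirit of Proposition \ref{Pfact} appear in \cite{CCHS2,CCHS3,BH}, and we follow \cite{CCHS2} in deducing ours from the construction of the incipient infinite cluster in \cite{CCHS1}. The differential equation refines the Aizenman--Newman argument for the susceptibility \cite{AN}. The bounds on long trails and on chords of loops are adapted from \cite{CW}.

\section{Review of some existing estimates}

The constants $c,C$ may change from line to line. Functions of two points are treated as matrices, and $J$ is the adjacency matrix of $\Z^d$. We use the BK inequality, Russo's formula and the tree-graph bounds freely; see \cite{G,AN}.

\subsection{Convolution bounds}
Since $d>6$, we have, for all $x,y,z$ and $n\ge1$,
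\begin{gather}
(gg)(x,y)\le C\br{x-y}^{4-d},\qquad \sum_z\br{x-z}^{4-d}g(z,y)\le C\br{x-y}^{6-d},\label{conv}\\
\sum_{z\in\Lambda_n}g(x,z)\le Cn^2,\qquad g(x,z)g(z,y)\le Cg(x,y)\big(g(x,z)+g(z,y)\big).\label{3G}
\end{gather}
So in any independent percolation whose two-point function is $O(g)$, the tree-graph bound gives
\begin{equation}\label{3pt}
P[x\lra y\lra z]\le Cg(x,y)\big(\br{x-z}^{4-d}+\br{y-z}^{4-d}\big).
\end{equation}

\subsection{Three inputs}
The following results are known under our standing assumption. We write $x\lra_U y$ for a connection inside $U$.

\begin{lemma}[{\cite[Theorem 1.1]{HMS}}]\label{LHMS}
For $q\le p_c$, one has $\tau_q(x,y)\le Cg(x,y)\exp(-c\sqrt{p_c-q}\,|x-y|)$.
\end{lemma}

Together with the lower bound of \cite{AN}, this gives $\chi(q):=\sum_x\tau_q(0,x)\asymp1/(p_c-q)$.

\begin{lemma}[\cite{CH,KN}]\label{LCH}
One has $\sum_{z\in\partial\Lambda_n}P_{p_c}[0\lra_{\Lambda_n}z]\le C$ and $P_{p_c}[0\lra\partial\Lambda_n]\le C/n^2$.
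\end{lemma}

\begin{lemma}[{\cite[Theorem 1.1]{CCHS1}}]\label{LIIC}
There is a probability measure $\nu$ with the following property. Let $V_n,Y_n\subset\Z^d\setminus\Lambda_n$ be such that $0$ and some point of $V_n$ lie in the same component of $\Z^d\setminus Y_n$. Then $P_{p_c}[F\mid0\lra_{\Z^d\setminus Y_n}V_n]\to\nu(F)$ for every cylinder event $F$.
\end{lemma}

Since the sets are arbitrary, the convergence is uniform in them, and $\nu$ is invariant under the lattice symmetries that fix the origin.

\subsection{Long trails}
The next bound is in \cite{CW} for $q=p_c$, and the proof is the same.

\begin{lemma}\label{Llong}
For $q\le p_c$, $R\ge1$ and all $x,y$, the $P_q$-probability that some open trail from $x$ to $y$ has diameter at least $R$ is at most $CR^{2-d}\exp(-cR\sqrt{p_c-q})$.
\end{lemma}

\begin{proof}
We may assume that $R\ge8$ and, by Lemma \ref{LHMS}, that $|x-y|\le R/8$. Cut the trail at its first visit $z$ to $x+\partial\Lambda_{\lfloor R/2\rfloor}$. Then $|z-y|\ge R/4$. Apply the BK inequality, then Lemma \ref{LCH} to the first piece and Lemma \ref{LHMS} to the second.
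\end{proof}

\section{Connections in distinct neighbouring clusters}

Consider a sequence, indexed by $N$, of independent bond percolations on $\Z^d$, not necessarily homogeneous. We call it \emph{admissible} if the edge parameters tend to $p_c$ uniformly, and if the two-point function $\tau$ is at most $Cg$ with $C$ independent of $N$. In this section we fix such a sequence and a number $\delta>0$.

\subsection{The two ends of a long connection}
Write $F_x$ for the translate of an event $F$ by $x$. The following is a version of the two-blob estimate of \cite{BH}.

\begin{lemma}\label{Lmix}
For cylinder events $F$ and $F'$, uniformly in $|x-y|\ge\delta N$,
$$P[F_x\cap F'_y\cap\{x\lra y\}]=\nu(F)\nu(F')\tau(x,y)+o(N^{2-d}).$$
\end{lemma}

\begin{proof}
Let $B=x+\Lambda_R$ and $B'=y+\Lambda_R$, where $R$ is fixed and so large that these boxes determine $F_x$ and $F'_y$. Let $Y$ be the union of the clusters of the points of $B'$ for the percolation in $\Z^d\setminus B$. Reveal all edges with an end in $Y$. This determines $F'_y$, and the other edges are still independent with their original laws. Let $V$ be the set of points of $B$ that are joined by an open edge to the cluster of $y$ in $\Z^d\setminus B$.

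By the BK inequality, the probability that two of the clusters forming $Y$ are joined to $B$ by open edges is $O(N^{4-2d})$. Outside of this revealed event, $x\lra y$ holds if and only if $x\lra_{\Z^d\setminus Y}V$.

Suppose that $V\ne\emptyset$. The last connection then has probability at least $c(R)>0$. Restricting it to $x+\Lambda_M$ changes it by an event of probability at most $C/M^2+o(1)$, by Lemma \ref{LCH}. Hence the conditional probability of $F_x$ given this connection differs by $o(1)$ from its value at $p_c$, uniformly in $V$ and $Y$. By Lemma \ref{LIIC}, that value is within $\eta_R$ of $\nu(F)$, where $\eta_R\to0$. Letting $N\to\infty$ and then $R\to\infty$, we get
$$P[F_x\cap F'_y\cap\{x\lra y\}]=\nu(F)P[F'_y\cap\{x\lra y\}]+o(N^{2-d}).$$
Now repeat the argument with the roles of $x$ and $y$ exchanged.
\end{proof}

\subsection{One constant per junction}
Take $n$ pairs $(x_i,y_i)$ with $|x_i-y_i|\ge\delta N$. Assume that any two of the $2n$ endpoints are either at distance at least $\delta N$ or nearest neighbours. In the second case we say that they form a \emph{junction}. For large $N$, each endpoint is in at most one junction.

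\begin{proposition}\label{Pfact}
There is a constant $\theta=\theta(d)\in[0,1]$ such that, for fixed $n$ and uniformly over such families with $k$ junctions,
$$P[x_i\lra y_i\text{ for all }i,\text{ in }n\text{ distinct clusters}]=\theta^k\prod_{i=1}^n\tau(x_i,y_i)+o(N^{n(2-d)}).$$
\end{proposition}

\begin{proof}
Let $\omega_1,\dots,\omega_n$ be independent copies of the percolation. Let $\bar C_j$ be the cluster of $x_j$ in $\omega_j$. Let $C_j\subset\bar C_j$ be its cluster in $\omega_j$ after the vertices of $C_1\cup\dots\cup C_{j-1}$ have been deleted (it is empty if $x_j$ is deleted). By exploring clusters one after the other, we see that the probability in the statement equals $P[y_j\in C_j\text{ for all }j]$. This event is contained in the event $E$ that $y_j\in\bar C_j$ for all $j$. We will approximate it, within $E$, by local events.

Write each junction as $(u,v)$, where $u$ belongs to the pair of smaller index. Fix $K\ge2$. To each endpoint $w$ we attach two concentric boxes $B_w\subset B^+_w$ of radii $K$ and $K^{2d}$. They are centred at $w$, except that for a junction $(u,v)$ we take $B_v=B_u$ and $B_v^+=B_u^+$. If $u$ belongs to pair $i$ and $v$ to pair $j$, put
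\begin{align*}
A_u&=\{z\in B_u:\ z\lra\partial B_u^+\text{ in }\omega_i\},\\
H_{uv}&=\{v\lra\partial B_u^+\text{ in }\omega_j\text{ by a path that avoids }A_u\}.
\end{align*}
We discard three events:
\begin{enumerate}
\item[$E_1$:] for some $i<j$, a point $z\in\bar C_i\setminus(B_{x_j}\cup B_{y_j})$ lies on a self-avoiding $\omega_j$-open path from $x_j$ to $y_j$;
\item[$E_2$:] some $\bar C_i$ meets a box $B_w^+$ that contains neither $x_i$ nor $y_i$;
\item[$E_3$:] $(B_{x_i}\lra B_{y_i})\circ(B_w\lra\partial B_w^+)$ holds in $\omega_i$, for some $i$ and some $w\in\{x_i,y_i\}$.
\end{enumerate}
By \eqref{3G} and \eqref{3pt}, $N^{n(d-2)}P[E\cap E_1]$ is bounded by a constant times a finite sum of terms
$$\sum_{z\notin B_{w'}}\br{w-z}^{4-d}g(z,w'),$$
where $w$ and $w'$ are endpoints of different pairs. Such a term is $O(K^{6-d})$ for a junction, and $O(N^{6-d})$ otherwise. By \eqref{3pt}, $N^{n(d-2)}P[E\cap E_2]\to0$. By the BK inequality and Lemma \ref{LCH}, $N^{n(d-2)}P[E\cap E_3]\le CK^{3d}K^{-4d}+o(1)$. In total, we discard a probability of at most $(C/K+o(1))N^{n(2-d)}$.

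We claim that on $E\setminus(E_1\cup E_2\cup E_3)$, one has $y_j\in C_j$ for all $j$ if and only if all the events $H_{uv}$ hold. Suppose by induction that $y_i\in C_i$ for all $i<j$, and let $U=C_1\cup\dots\cup C_{j-1}$.

Let $(u,v)$ be a junction between pairs $i<j$. Clearly $C_i\cap B_u\subset A_u$. Conversely, let $z\in A_u$ and take an $\omega_i$-open path in $B_u^+$ from $z$ to $\partial B_u^+$. Since $E_3$ fails, it meets a path in $C_i$ from $x_i$ to $y_i$. Since $E_2$ fails, it avoids $C_1,\dots,C_{i-1}$. So $z\in C_i$. Using $E_2$ again, we get $U\cap B_v=A_u$. Likewise $U\cap B_w=\emptyset$ for an endpoint $w$ of pair $j$ that forms no junction with an earlier pair.

It follows that $y_j\in C_j$ implies $H_{uv}$ for each junction with $v\in\{x_j,y_j\}$. Conversely, suppose that these events hold. For both $w\in\{x_j,y_j\}$ there is then an $\omega_j$-open path in $B_w^+$ from $w$ to $\partial B_w^+$ that avoids $U\cap B_w$. Take also an $\omega_j$-open path from $B_{x_j}$ to $B_{y_j}$ that meets these boxes only at its ends. Since $E_3$ fails, it meets the two previous paths. We obtain a self-avoiding open path from $x_j$ to $y_j$ that avoids $U\cap(B_{x_j}\cup B_{y_j})$. Since $E_1$ fails, it avoids $U$. This proves the claim.

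Finally, Lemma \ref{Lmix}, applied to each $\omega_i$, gives
$$P\Big[E\cap\bigcap H_{uv}\Big]=\theta_K^k\prod_i\tau(x_i,y_i)+o(N^{n(2-d)}),$$
where $\theta_K$ is the probability of $H_{uv}$ for two independent samples of $\nu$ centred at $u$ and $v$. By symmetry, $\theta_K$ depends only on $K$ and $d$. Let $K\to\infty$ along a sequence for which $\theta_K$ converges, and call the limit $\theta$.
\end{proof}

For Russo's formula we need the following consequence. For fixed $M$, uniformly in $x$,
\begin{equation}\label{piv}
\sum_{u,y\in x+\Lambda_{MN}}\ \sum_{v\sim u}\big|P[x\lra u,\ v\lra y,\ u\not\lra v]-\theta\tau(x,u)\tau(v,y)\big|=o(N^4).
\end{equation}
Indeed, by the BK inequality and \eqref{3G}, the terms in which two of $x,u,y$ are within distance $\delta N$ contribute at most $C\delta^2N^4$. Proposition \ref{Pfact} applies to the others.

\section{The two-point function just below $p_c$}

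For $\lambda>0$ and $\xi\in[-\pi N,\pi N]^d$, put
$$Q_\lambda=\frac{\theta}{(1-p_c)N^2}\,J\tau_{p_c-\lambda/N^2},\qquad f_\lambda(\xi)=\sum_xQ_\lambda(0,x)\cos(\xi\cdot x/N).$$
Asymptotics of the following kind are usually obtained from the lace expansion. Here we derive them from \eqref{tpe}.

\begin{proposition}\label{Pres}
One has $\theta>0$, and there is a sequence $\sigma_N\asymp1$ such that
$$f_\lambda(\xi)=\frac1{\lambda+\sigma_N\|\xi\|^2/2}+o(1),$$
uniformly in $\xi$ and locally uniformly in $\lambda\in(0,\infty)$. If $\tau_{p_c}(0,x)\sim A\|x\|^{2-d}$, then $\sigma_N$ converges.
\end{proposition}

\begin{proof}
\emph{The differential equation.} Let $\theta'=\theta/(1-p_c)$. For $q<p_c$, Russo's formula reads
\begin{equation}\label{russo}
\partial_q\tau_q(0,y)=\frac1{1-q}\sum_u\sum_{v\sim u}P_q[0\lra u,\ v\lra y,\ u\not\lra v].
\end{equation}
Take $q=p_c-\lambda/N^2$. We apply \eqref{piv}, and bound the terms with $u$ or $y$ outside $\Lambda_{MN}$ by the BK inequality and Lemma \ref{LHMS}. This gives
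$$\sum_y|\partial_q\tau_q(0,y)-\theta'(\tau_qJ\tau_q)(0,y)|=o(N^4),$$
locally uniformly in $\lambda$. Hence, uniformly in $\xi$,
\begin{equation}\label{ode}
\partial_\lambda f_\lambda(\xi)=-f_\lambda(\xi)^2+o(1).
\end{equation}
Since $\chi(q)\asymp1/(p_c-q)$, we also get $(1/\chi)'(q)\to-2d\theta'$ as $q\uparrow p_c$, and so $1/\chi(q)=(2d\theta'+o(1))(p_c-q)$. Therefore $\theta>0$ and $f_\lambda(0)\to1/\lambda$.

Now take any sequence $\xi_N$. By \eqref{ode}, along a subsequence, $f_\lambda(\xi_N)$ converges locally uniformly to a solution of $f'=-f^2$ on $(0,\infty)$. Such a solution equals $1/(\lambda+\psi)$ for some $\psi\in[0,\infty]$, and
\begin{equation}\label{psi}
\psi=\lim_{\lambda\to\infty}\lim_{N\to\infty}\lambda^2\big(f_\lambda(0)-f_\lambda(\xi_N)\big).
\end{equation}

\emph{Identification of $\psi$.} Integrating \eqref{russo} and using the BK inequality,
\begin{equation}\label{diff}
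0\le\tau_{p_c}(0,x)-\tau_q(0,x)\le C(p_c-q)\br x^{4-d}.
\end{equation}
So $Q_\lambda(0,x)\ge cN^{-2}n^{2-d}$ on $\Lambda_n$, where $n=\lfloor c'N/\sqrt\lambda\rfloor$ and $c'$ is small. For $k\in[-\pi,\pi]^d$ one has $\sum_{x\in\Lambda_n}(1-\cos(k\cdot x))\ge cn^d\min(1,n^2\|k\|^2)$. Hence, for large $N$,
\begin{equation}\label{low}
\lambda^2(f_\lambda(0)-f_\lambda(\xi))\ge c\min(\lambda,\|\xi\|^2).
\end{equation}
On the other hand, Lemma \ref{LHMS} gives $\sum_xQ_\lambda(0,x)|x/N|^j\le C\lambda^{-1-j/2}$ for $j=2,4$. By Taylor's formula and lattice symmetry,
\begin{equation}\label{taylor}
\lambda^2(f_\lambda(0)-f_\lambda(\xi))=v_{N,\lambda}\|\xi\|^2+O(\|\xi\|^4/\lambda),
\end{equation}
where $v_{N,\lambda}\le C$ does not depend on $\xi$. The constants in \eqref{low} and \eqref{taylor} do not depend on $\lambda$.

Let $e_1$ be the first basis vector and define $\sigma_N$, for large $N$, by $f_1(e_1)=1/(1+\sigma_N/2)$. By \eqref{psi}, \eqref{low} and \eqref{taylor} with $\xi_N=e_1$, we have $\sigma_N\asymp1$. Pass to a subsequence along which $\sigma_N\to\sigma$. If $\|\xi_N\|\to\infty$, then $\psi=\infty$ by \eqref{low}. If $\xi_N\to\xi$, then comparing \eqref{taylor} at $\xi_N$ and at $e_1$ gives $\psi=\sigma\|\xi\|^2/2$. Since $\xi_N$ was arbitrary, the uniform estimate follows.

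\emph{Convergence of $\sigma_N$.} Assume that $\tau_{p_c}(0,x)\sim A\|x\|^{2-d}$. Let $\varphi\ge0$ be a nonzero continuous function with compact support in $\R^d\setminus\{0\}$. Along a subsequence with $\sigma_N\to\sigma$, the sum $\sum_xQ_\lambda(0,x)\varphi(x/N)$ tends to $(\lambda-\sigma\Delta/2)^{-1}\varphi(0)$. By \eqref{diff}, this limit is also $2d\theta'A\int\|x\|^{2-d}\varphi(x)dx+O(\lambda)$. Letting $\lambda\to0$ determines $\sigma$.
\end{proof}

\section{From loop-clusters to necklaces}

\subsection{Sprinkling}
Until Section \ref{Sabove}, let $p=p_c+m_N\sigma_N/N^2$ with $m_N\to m<m_*$. For $\beta\ge2|m|+1$, put
$$q=p_c-\beta\sigma_N/N^2,\qquad s=\frac{p-q}{1-q}\asymp\frac\beta{N^2},\qquad \rho=\beta+m.$$
Each edge of $\Z^d$ is \emph{black} with probability $q$. Independently, each edge of $\Lambda_N$ is \emph{sprinkled} with probability $s$. An edge is \emph{open} if it is black or sprinkled, and \emph{red} if it is open but not black. The open edges of $\Lambda_N$ form a percolation of parameter $p$.

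A \emph{necklace} is a sequence of $k\ge3$ sprinkled edges $(u_1,v_1),\dots,(u_k,v_k)$ such that $v_i$ and $u_{i+1}$ lie in the same black cluster for each $i\in\Z/k\Z$, and these $k$ clusters are distinct. We identify the $2k$ sequences that differ by rotation or reversal. The position and the diameter of a necklace are those of the midpoints of its edges.

Write $\tau=\tau_q$, and let $J_N$ be the adjacency matrix of $\Lambda_N$, extended by zero. By \eqref{3G},
\begin{equation}\label{gsg}
g(sJ_N)g\le C\beta g.
\end{equation}
The weight of one link of a necklace will be $W=\theta sJ\tau=(1+o(1))\rho\sigma_NQ_{\beta\sigma_N}$. By Proposition \ref{Pres}, uniformly in $\xi\in[-\pi N,\pi N]^d$,
\begin{equation}\label{What}
\sum_xW(0,x)\cos(\xi\cdot x/N)=\frac{\beta+m}{\beta+\|\xi\|^2/2}+o(1).
\end{equation}

\subsection{No blow-up below $m_*$}
The next lemma is trivial when $p\le p_c$, so it is not needed for Theorem \ref{T1}.

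\begin{lemma}\label{Lapriori}
There are $\beta_0$ and $C_0$ such that, for each $\beta\ge\beta_0$ and all large $N$, the two-point function $\tilde\tau$ of the open edges satisfies $\tilde\tau\le C_0g$ on $\Z^d\times\Z^d$.
\end{lemma}

\begin{proof}
Since $\tilde\tau$ decreases with $\beta$, it suffices to treat one value of $\beta$. Choose $\ell>1$ with $m':=m_*/\ell^2>m$. Let $h(x)=\prod_i\cos(\pi x_i/(2\ell N))$ and $h_N=h1_{\Lambda_N}$. Then $h\ge c>0$ on $\Lambda_N$ and $h\ge0$ on $\Lambda_{\ell N}$. By \eqref{What} and reflection symmetry, $h$ is an eigenfunction of $W$ with eigenvalue $(\beta+m)/(\beta+m')+o(1)$. By Lemma \ref{LHMS}, $\sum_{y\notin\Lambda_{\ell N}}W(x,y)\le Ce^{-c\sqrt\beta}$ for $x\in\Lambda_N$. So on $\Lambda_N$,
$$Wh_N\le\Big(1-\frac{m'-m}{\beta+m'}+Ce^{-c\sqrt\beta}+o(1)\Big)h.$$
Fix $\beta$ so large that the bracket is at most some $\alpha\in(0,1)$ for large $N$.

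For $t\in[0,1]$, let $\tilde\tau_t$ be the two-point function when the sprinkling density is $ts$. Put
$$w(t)=\max_{x\in\Lambda_N}\frac{(\theta sJ\tilde\tau_th_N)(x)}{h(x)}.$$
This function is Lipschitz, and $w(0)\le\alpha$. We first show that
\begin{equation}\label{boot}
w(t)\le1/(1-\alpha)\quad\text{implies}\quad\tilde\tau_t\le Cg,
\end{equation}
with $C$ independent of $N$ and $t$. Cutting a path at its first red edge gives $\tilde\tau_t\le\tau+\tau(sJ_N)\tilde\tau_t$. Iterating this $d$ times and using \eqref{gsg}, we get $\tilde\tau_t\le Cg+(\tau sJ_N)^d\tilde\tau_t$. On $\Lambda_N\times\Lambda_N$, the matrix $(\tau sJ_N)^d$ is at most $CN^{-d}$, because a product of more than $d/2$ copies of $N^{-2}g$ on $\Lambda_N$ has this bound. The hypothesis on $w(t)$ gives $\sum_{z\in\Lambda_N}\tilde\tau_t(z,y)\le CN^2$ for $y\in\Lambda_N$. So $\tilde\tau_t\le Cg$ on $\Lambda_N\times\Lambda_N$. Two more applications of the first-red-edge inequality, one in each variable, extend this to all of $\Z^d$.

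As long as $w(t)\le1/(1-\alpha)$, the percolation is thus admissible. Russo's formula for the sprinkled edges and \eqref{piv} then give, on $\Lambda_N$ and uniformly in such $t$,
$$\partial_t(\theta sJ\tilde\tau_th_N)=(\theta sJ\tilde\tau_t)(\theta sJ_N\tilde\tau_th_N)+o(1)\le w(t)^2h+o(1).$$
So $w'\le w^2+o(1)$ almost everywhere, until $w$ reaches $1/(1-\alpha)$. The solution of $y'=y^2$ with $y(0)=\alpha$ is at most $\alpha/(1-\alpha)$ on $[0,1]$. Hence, for large $N$, $w$ never reaches $1/(1-\alpha)$, and \eqref{boot} applies at $t=1$.
\end{proof}

From now on $\beta\ge\beta_0$. For fixed $\beta$ and $\eps>0$, we deduce that for all $x,y$,
\begin{equation}\label{long}
P[\text{some open trail from $x$ to $y$ has diameter at least }\eps N]\le CN^{2-d}.
\end{equation}
To see this, we may assume that $|x-y|\le\eps N/8$. The probability that the trail uses a red edge with an end farther than $\eps N/4$ from $x$ is at most $CN^ds(\eps N)^{4-2d}$, by the BK inequality. If it uses no such edge, it contains a black trail of diameter at least $\eps N/4$, each end of which is $x$, $y$ or an end of a red edge of the trail. By Lemmas \ref{Llong} and \ref{Lapriori}, this has probability at most $C(1+sN^2)^2(\eps N)^{2-d}$.

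\subsection{No long black arcs and no long chords}
Let $\eps\in(0,1)$ and $r=\eps N$. Consider the following events.
\begin{enumerate}
\item[$G_1$:] No open loop that meets $\Lambda_{2N}$ has a black subtrail of diameter at least $r$.
\item[$G_2$:] No points $x,y\in\Lambda_{2N}$ are joined by three edge-disjoint open trails, two of which have diameter at least $r$. (We allow $x=y$ and trails of length zero.)
\item[$G_3$:] No two necklaces of diameter at least $2r$ share a black cluster.
\end{enumerate}

\begin{lemma}\label{Lgood}
For fixed $\eps$, one has $\lim_{\beta\to\infty}\liminf_{N\to\infty}P[G_1\cap G_2]=1$.
\end{lemma}

\begin{proof}
By \eqref{long} and the BK inequality, $G_2$ fails with probability at most
$$C\sum_{x,y\in\Lambda_{2N}}g(x,y)N^{4-2d}=O(N^{6-d}).$$

For $G_1$ we use constants that depend on $\eps$ but not on $\beta$. If the offending loop has a red edge, extend the black subtrail until it meets a red edge at both ends. Summing over these one or two edges, Lemmas \ref{Llong} and \ref{Lapriori} bound the probability by
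$$C(sN^d+s^2N^{d+2})N^{2-d}e^{-c\sqrt\beta}\le C\beta^2e^{-c\sqrt\beta}.$$
For an entirely black loop, realize the black edges as those whose independent uniform label is at most $q$. Let $e$ be the edge of the loop with the largest label $t$. Its ends are joined by a trail of edges with smaller labels, of diameter at least $R_e=\max(r,\operatorname{dist}(e,\Lambda_{2N}))$. By Lemma \ref{Llong}, the probability is at most
\[
C\sum_eR_e^{2-d}\int_0^qe^{-cR_e\sqrt{p_c-t}}\,dt\le C\sum_eR_e^{-d}e^{-cR_e\sqrt\beta/N}\le Ce^{-c\sqrt\beta}.\qedhere
\]
\end{proof}

The event $G_3$ will be handled in Proposition \ref{Ppoisson}.

\subsection{One necklace per large loop-cluster}

\begin{lemma}\label{Lgeom}
Assume $G_1\cap G_2\cap G_3$ and $r\ge1$. Let $L$ be a loop-cluster of the open edges of $\Z^d$ that meets $\Lambda_N$ and has diameter at least $10r$. Then $L$ contains exactly one necklace of diameter at least $2r$, and is within Hausdorff distance $3r$ of it. The edges of this necklace are the red pivotal edges of $L$, in the same cyclic order. Every pivotal edge is within distance $2r$ of the red pivotal edge that precedes it.
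\end{lemma}

\begin{proof}
Any two points of $L$ lie on a common loop, so $L\subset\Lambda_{2N}$ by $G_1$. Call a loop in $L$ \emph{big} if its diameter is at least $2r$. Let $\gamma$ be a big loop. A \emph{chord} of $\gamma$ is an open trail with both ends on $\gamma$ and no edge in $\gamma$. We make three observations.

(a) The ends of a chord cut $\gamma$ into two arcs, one of which has diameter at least $r$. By $G_2$, every chord thus has diameter less than $r$. Each point of $L\setminus\gamma$ lies on a chord, so $L$ is within distance $r$ of $\gamma$. In particular $\diam\gamma\ge\diam L-2r\ge8r$, and the big loops are exactly those of diameter at least $\diam(L)/2$.

(b) Consequently, each chord forms a big loop with one of the two arcs.

(c) Any other big loop $\gamma'$ shares a vertex with $\gamma$. Otherwise, two edge-disjoint paths between $\gamma$ and $\gamma'$, together with an arc of $\gamma'$ of diameter at least $r$, would form a chord that contradicts (a).

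Among the big loops with the fewest red edges, let $\gamma$ be a shortest one. It is simple, because splitting it at a repeated vertex would leave a big loop. By $G_1$, its black arcs have diameter less than $r$, so it has at least three red edges. If two of these arcs were in the same black cluster, there would be a black chord between two different arcs, and (b) would give a big loop with fewer red edges. So the red edges of $\gamma$ form a necklace. By (a), it is within distance $3r$ of $L$, and its diameter is at least $4r$.

Conversely, any necklace in $L$ of diameter at least $2r$ can be completed to a big loop by paths in its black clusters. By (c), two such necklaces share a cluster, so $G_3$ gives uniqueness.

Every red pivotal edge is on $\gamma$, hence in the necklace. If a red edge is not pivotal, we can carry out the minimization among the big loops that avoid it. This produces a necklace without that edge, which must be the same necklace.

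Finally, remove the pivotal edges from any big simple loop. By (b), the remaining arcs lie in different components of $L$ minus its pivotal edges. So the pivotal edges arrange these components in a ring, and their cyclic order is the same on all big simple loops. Reading this order on $\gamma$ gives the remaining assertions.
\end{proof}

\section{The Poisson limit of the necklaces}

A \emph{polygon} is a sequence of $k\ge3$ points of $\bar D$, up to rotation and reversal. A necklace defines a polygon, made of the midpoints of its edges divided by $N$. Let $p_t$ be the Brownian heat kernel and $\Gamma_\beta=\int_0^\infty e^{-\beta t}p_t\,dt$. Let $\pi_\beta$ be the measure on polygons induced by
$$\sum_{k\ge3}\frac1{2k}\prod_{i\in\Z/k\Z}\rho\,\Gamma_\beta(x_{i+1}-x_i)\,1_D(x_i)\,dx_i.$$

\subsection{Brownian loops observed at Poisson times}
Under the measure $\frac12e^{mT}\mu$ on loops in $\R^d$, mark each loop at the times of a Poisson process of rate $\rho$. Say that the loop is \emph{retained} if it has at least three marks and all the marked points are in $D$.

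\begin{lemma}\label{Lbrown}
The polygon of marked points of a retained loop has distribution $\pi_\beta$. After increasing $\beta_0$ if necessary, the retained loops of diameter at least $a$ have finite mass for each $a>0$. The mass of those among them that are not contained in $D$ tends to $0$ as $\beta\to\infty$.
\end{lemma}

\begin{proof}
A loop has $k$ marks with probability $e^{-\rho T}(\rho T)^k/k!$. Root it at a uniformly chosen mark. The gaps $t_1,\dots,t_k$ between marks then have density $(k-1)!/T^{k-1}$ on the simplex. Multiplying by $e^{mT}/(2T)$, we find that the gaps and the marked points have joint density $\frac1{2k}\prod_i\rho e^{-\beta t_i}p_{t_i}(x_{i+1}-x_i)$. This proves the first claim.

Let $O(\gamma)$ be the time that $\gamma$ spends outside $D$. The loop is retained with probability at most $e^{-\rho O(\gamma)}1_{\{\gamma\cap D\ne\emptyset\}}$, and $O(\gamma)>0$ for $\mu$-almost every loop not contained in $D$. By dominated convergence, it suffices to find one $\rho$ with
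$$\int e^{mT-\rho O(\gamma)}\,1_{\{\gamma\cap D\ne\emptyset,\ \diam\gamma\ge a\}}\,d\mu<\infty\quad\text{for all }a>0.$$
By the Gaussian tails of the bridge, the loops with $T\le1$ contribute a finite amount, and so do those with $T>1$ and root $|x|>2T^2$. The bottom $E_\rho$ of the spectrum of $-\Delta/2+\rho1_{D^c}$ increases to $m_*$ as $\rho\to\infty$, so we can choose $\rho$ with $E_\rho>m$. The diagonal of the corresponding heat kernel is at most $Ce^{-E_\rho T}$ for $T\ge1$. By the Feynman--Kac formula, the remaining loops contribute at most $C\int_1^\infty T^{2d}e^{(m-E_\rho)T}dT<\infty$.
\end{proof}

The same bound shows that $\mu_m[\diam\gamma\ge a]<\infty$.

\subsection{Counting necklaces}

\begin{proposition}\label{Ppoisson}
Fix $\beta\ge\beta_0$ and $a>0$. The polygons of the necklaces of diameter at least $aN$ converge in law to a Poisson process with intensity $1_{\{\diam\ge a\}}\pi_\beta$. With probability tending to $1$, no two of these necklaces share a black cluster.
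\end{proposition}

\begin{proof}
\emph{Step 1: truncation.} Each such necklace lies on an open loop of diameter at least $aN$. By \eqref{long}, the expected number of sprinkled edges on such loops is at most $CN^dsN^{2-d}\le C$. If two sprinkled edges lie on the same such loop, one of the two trails between them is long. So the expected number of such pairs at distance at most $\delta N$ is at most $Cs^2N^d(\delta N)^2N^{2-d}\le C\delta^2$.

Let $\mathcal A$ be the set of polygons of diameter at least $a$ with at most $K$ points, at mutual distances at least $\delta$. Outside an event of probability $C/K+C\delta^2$, all our necklaces are in $\mathcal A$. Since $\pi_\beta[\diam\ge a]<\infty$, it is enough to prove the proposition for necklaces in $\mathcal A$, with $K$ and $\delta$ fixed. Fix a Borel set $U\subset\mathcal A$ whose boundary has Lebesgue measure zero.

\emph{Step 2: cyclic sums.} We claim that
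\begin{equation}\label{cyc}
\sum_{k=3}^K\frac1{2k}\sum_{(u_1,\dots,u_k)/N\in U}\ \prod_{i\in\Z/k\Z}W(u_i,u_{i+1})\longrightarrow\pi_\beta(U).
\end{equation}
Let $\bar W(x,y)$ be the integral of $\rho\Gamma_\beta$ over the cube of side $1/N$ centred at $(y-x)/N$. This matrix also satisfies \eqref{What}. Indeed, the associated step function converges to $\rho\Gamma_\beta$ in $L^1$. Its Fourier transform is that of $\bar W$ times $\prod_i\frac{\sin(\xi_i/2N)}{\xi_i/2N}$, a factor that is bounded below and tends to $1$ locally uniformly. Hence $W-\bar W$ tends to $0$ in operator norm on $\ell^2(\Z^d)$.

The products in \eqref{cyc} are $O(N^{-dk})$, so we may assume that $U$ is a product of cubes at positive distance from each other. Replace $W$ by $\bar W$, one factor at a time. When we replace the factor with arguments $(u_1,u_2)$ and keep $u_3,\dots,u_k$ fixed, the other factors equal $N^{-d(k-1)}$ times a bounded function of $u_1$ times a bounded function of $u_2$. This is where we use $k\ge3$. So each replacement costs $O(\|W-\bar W\|)$. With $\bar W$, the sum is a Riemann sum, and \eqref{cyc} follows.

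\emph{Step 3: necklaces with no common cluster.} Let $Y_j$ be the number of ordered $j$-tuples of necklaces in $U$ whose black clusters are all distinct. Then
\begin{equation}\label{Yj}
E[Y_j]\to\pi_\beta(U)^j.
\end{equation}
Indeed, by the BK inequality, a given choice of $n$ edges in total has probability at most $C(sN^{2-d})^n\le CN^{-dn}$. So the choices in which two different necklaces come within distance $\delta'N$ contribute $O(\delta'^d)$. To the other choices we apply Proposition \ref{Pfact}, with one junction per edge. Summing over the $v_i$ turns each factor $\theta s\tau(v_i,u_{i+1})$ into $W(u_i,u_{i+1})$. Now use \eqref{cyc} and let $\delta'\to0$.

\emph{Step 4: common clusters are negligible.} We show that the expected number of tuples counted by $Y_j$ that share a cluster with some further necklace in $\mathcal A$ tends to $0$. The further necklace contains a chain of $l\in[1,K]$ new sprinkled edges, linked through new black clusters, that leads from a point $z$ in a cluster $C_1$ of the tuple to a point $z'$ in a cluster $C_2$ of the tuple. By the BK inequality, this chain has weight at most $S(z,z')$, where $S=\sum_{l\le K}sJ_N(\tau sJ_N)^{l-1}$. In the bound $CN^{-dn}$ of Step 3, each cluster contributed a factor $N^{2-d}$. We compute the additional factor.

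Suppose that $C_1\ne C_2$. By \eqref{3pt}, the additional factor is at most a constant times a sum of four terms $\sum_{z,z'}\br{w-z}^{4-d}S(z,z')\br{z'-w'}^{4-d}$ with $w,w'\in\Lambda_N$. The matrix $S$ is symmetric with row sums $O(N^{-2})$. By the Cauchy--Schwarz inequality, each term is at most
$$CN^{-2}\sum_{z\in\Lambda_{2N}}\br z^{8-2d}=O(1/N).$$

Suppose that $C_1=C_2$. The chain is then the whole further necklace, so $|z-z'|\ge\delta N/2$, and $S(z,z')\le Cs^2N^{2-d}$ by \eqref{gsg}. Let $x,y$ be the two points of the tuple that $C_1$ connects. By the tree-graph bound and \eqref{conv},
$$\sum_{z,z'}P_q[x\lra y\lra z\lra z']\le\chi(q)^3(\tau\tau)(x,y)+2\chi(q)^2(\tau\tau\tau)(x,y)\le CN^8N^{2-d}.$$
So the additional factor is $O(s^2N^{2-d}N^8)=O(N^{6-d})$.

\emph{Conclusion.} Let $Z$ be the number of necklaces in $U$ that share no cluster with another necklace in $\mathcal A$. By \eqref{Yj} and Step 4, the $j$-th factorial moment of $Z$ tends to $\pi_\beta(U)^j$. So $Z$ is asymptotically Poisson with mean $\pi_\beta(U)$. By Step 4 with $j=1$ and $U=\mathcal A$, with probability tending to $1$ no two necklaces in $\mathcal A$ share a cluster, and then $Z$ counts all the necklaces in $U$. Since $\pi_\beta$ has no atoms, the convergence of these counts for all such $U$ implies that of the point process \cite{K}.
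\end{proof}

\section{Scaling limits}

\subsection{Below the threshold}

\begin{proof}[Proof of Theorem \ref{T2}(i), and hence of Theorem \ref{T1}]
By scaling, the diameter has no atoms under $\mu$. So the infinitely many loops of $\mathcal L_m$ have distinct diameters, which tend to $0$. Fix $a,\eta>0$. It suffices to construct, for large $N$, a coupling in which the following holds with probability at least $1-3\eta$: the loop-clusters $L$ of $\Lambda_N$ of diameter greater than $aN$ are in bijection with the loops $\gamma\in\mathcal L_m$ of diameter greater than $a$, and both $L/N$ and $X_L$ are within distance $\eta$ of the corresponding $\gamma$.

Take a Poisson process with intensity $\frac12e^{mT}\mu$, and let $\mathcal L_m$ consist of its loops that are contained in $D$. Call a loop of $\mathcal L_m$ \emph{relevant} if its diameter is at least $a/2$.

\emph{Choice of $\eps$.} Take $\eps<\min(a,\eta,1)/100$ so small that, with probability at least $1-\eta$, each relevant loop stays at distance $10\eps$ from $\partial D$, has diameter outside $[a-20\eps,a+20\eps]$, and moves by at most $\eta/2$ during any time interval of length $5\eps$.

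\emph{Choice of $\beta$.} Mark the Brownian loops at rate $\rho$, and mark each $X_L$ at its red pivotal edges. Say that a loop is \emph{evenly marked} if each interval $I$ of its time circle contains between $\rho(|I|-\eps)$ and $\rho(|I|+\eps)$ marks.

Given the open edges, each open edge of $\Lambda_N$ is red independently with probability $(p-q)/p=(\rho+o(1))\zeta_N$. Let $\Sigma$ be the total duration of the loops $X_L$ with $\diam L>aN$. Its law does not depend on $\beta$, and \eqref{long} with $\beta=\beta_0$ gives $E[\Sigma]\le C\zeta_NN^dN^{2-d}\le C$. By Kolmogorov's maximal inequality, all these $X_L$ are evenly marked except with probability $C/(\rho\eps^2)+o(1)$.

By this estimate, Lemmas \ref{Lgood} and \ref{Lbrown}, and Proposition \ref{Ppoisson}, we can fix $\beta$ such that for large $N$ the following all hold with probability at least $1-\eta$:
\begin{itemize}
\item the events $G_1$, $G_2$ and $G_3$;
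\item the relevant loops and the loops $X_L$ with $\diam L>aN$ are evenly marked;
\item each relevant loop has at least three marks, and its arcs between consecutive marks have diameter at most $\eps$;
\item each retained loop of diameter at least $a/2$ is contained in $D$.
\end{itemize}

\emph{The coupling.} By Lemma \ref{Lbrown} and Proposition \ref{Ppoisson}, for large $N$ there is a coupling in which, with probability at least $1-\eta$, the necklaces of diameter at least $aN/2$ are in bijection with those polygons of retained loops that have diameter at least $a/2$. Matched polygons have the same number of points, and corresponding points are within distance $\eps$. We work on the intersection of all the above events.

Let $L'$ be a loop-cluster of $\Lambda_N$ of diameter greater than $aN$, and let $L\supset L'$ be the loop-cluster of the open edges of $\Z^d$ that contains it. By Lemma \ref{Lgeom}, its necklace has diameter at least $(a-6\eps)N$, so it is matched to a relevant loop $\gamma$. Then $L/N$ is within Hausdorff distance $5\eps$ of $\gamma$. It follows that $L\subset\Lambda_N$, so $L=L'$, and that $\diam\gamma>a$. Conversely, a loop $\gamma\in\mathcal L_m$ of diameter greater than $a$ is matched to a necklace. The loop-cluster that contains this necklace is, after rescaling, within $5\eps$ of $\gamma$. So it lies in $\Lambda_N$ and has diameter greater than $aN$. By the uniqueness in Lemma \ref{Lgeom}, these two maps are inverse to each other.

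It remains to compare the parametrizations. Root $X_L$ and $\gamma$ at corresponding marks and orient them in the same way. Let $t'_i$ and $t_i$ be the times of their marks, and $T'$ and $T$ their durations. Since both are evenly marked, we have $|t'_i-t_i|\le2\eps$, $|T'-T|\le2\eps$ and $t'_{i+1}-t'_i\le\eps$. Let $t\in[0,1]$ satisfy $t'_i\le tT'\le t'_{i+1}$. By Lemma \ref{Lgeom}, $|X_L(tT')-\gamma(t_i)|\le3\eps$. Also $|tT-t_i|\le5\eps$, so $|\gamma(tT)-\gamma(t_i)|\le\eta/2$. The distance between $X_L$ and $\gamma$ is therefore at most $5\eps+\eta/2<\eta$.
\end{proof}

\subsection{At and above the threshold}\label{Sabove}

\begin{proof}[Proof of Theorem \ref{T2}(ii)]
Choose finitely many closed balls in $D$ such that any set meeting all of them is $\eta/2$-dense in the cube. Let $U\subset D$ be open, with Dirichlet eigenvalues $\lambda_j(U)$ for $-\Delta/2$. Then
$$\mu_m[\gamma\subset U,\ T\ge1]=\frac12\int_1^\infty\sum_je^{(m-\lambda_j(U))T}\,\frac{dT}T.$$
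As $m\uparrow m_*$, this tends to infinity for $U=D$. It stays bounded when $U$ is $D$ minus one of the balls, because then $\lambda_1(U)>m_*$. So the $\mu_m$-mass of the loops that meet all the balls tends to infinity.

For $m<m_*$ close enough to $m_*$, the soup $\mathcal L_m$ thus contains an $\eta/2$-dense loop with probability as close to $1$ as we wish. By (i), the percolation with parameter $p_c+m\sigma_N/N^2$ has an $\eta N$-dense loop-cluster with at least this probability, in the limit $N\to\infty$. This event is increasing, and $m_N\ge m$ for large $N$.
\end{proof}

The last assertion of Theorem \ref{T2} follows from Proposition \ref{Pres}, since a convergent $\sigma_N$ can be replaced by its limit in both (i) and (ii).

\subsection{What is not proved here}
For $7\le d\le10$, our results are conditional on \eqref{tpe}, like those of \cite{CW}. Under \eqref{tpe} alone we have not shown that $\sigma_N$ converges; this has no bearing on Theorem \ref{T1}. Finally, we have measured time along the loops by counting pivotal edges. The results of \cite{BH,CCHS2} for typical clusters suggest that the graph length gives the same time up to a constant factor, but we have not proved this for loops.

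\end{document}
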